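\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lra}{\longrightarrow}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
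\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The rational stable range]{The rational stable range for\\ moduli spaces of high dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Galatius and Randal-Williams computed the rational cohomology of the moduli space of the manifold $\#^g S^n\times S^n$, $n\geq 3$, in the limit $g\to\infty$. We show that their answer is already correct in degrees less than $2g-2$ if $n$ is odd, and in degrees less than $2g-3$ if $n$ is even and $g\geq 6$. The slope $2$ is best possible. The ranges known before had slope less than $1$.

As part of the proof we double Borel's stable range for $\Sp_{2g}(\Z)$ and $\OO_{g,g}(\Z)$, with arbitrary algebraic coefficients.
\end{abstract}

\maketitle

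\section{Introduction and statement of results}

Fix $n\geq 3$, let $W_g=\#^gS^n\times S^n$, and write $X_g=B\Diff(W_g,D^{2n})$. The cohomology of $X_g$ is the ring of characteristic classes of smooth $W_g$-bundles containing a trivialised disc bundle. Evaluating a class $c\in H^{2n+k}(B\SO(2n);\Q)$ on the vertical tangent bundle and integrating over the fibre gives the generalised Mumford--Morita--Miller class $\kappa_c\in H^k(X_g;\Q)$. Let $\mathcal B$ consist of the monomials of degree greater than $2n$ in the Euler class and the Pontryagin classes $p_i$ with $(n+1)/4\leq i<n$. Galatius and Randal-Williams \cite[Theorem 1.1]{GRW14} proved a high dimensional form of Mumford's conjecture: the homomorphisms
\[
\alpha_g\colon \Q[\kappa_c\mid c\in\mathcal B]\lra H^*(X_g;\Q)
\]
become an isomorphism in the inverse limit over $g$.

To apply this to a manifold of given genus, one must know the degrees in which $\alpha_g$ is itself an isomorphism. We determine this range up to a bounded error. Throughout the paper we assume that $g\geq2$ if $n$ is odd and that $g\geq 6$ if $n$ is even, and we put
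\[
N_g=\begin{cases}2g-2& n\text{ odd},\\ 2g-3& n\text{ even}.\end{cases}
\]

\begin{theorem}\label{thm:main}
The map $\alpha_g$ is an isomorphism in degrees less than $N_g$, and is injective in degree $N_g$.
\end{theorem}

The next theorem shows that there is little room for improvement. We write $A_g^{\mathrm{Sat}}$ for the Satake compactification of the moduli space of principally polarised abelian varieties, and $o(m)$ for the number of partitions of $m$ into odd parts.

\begin{theorem}\label{thm:sharp}\mbox{}
\begin{enumerate}[(i)]
\item The map $\alpha_g$ is not injective in degree $2g$ if $n$ is odd, and is not injective in degree $4\lfloor g/2\rfloor+4$ if $n$ is even.
\item If $n$ is odd, the cokernel of $\alpha_g$ in degree $2g-2$ has dimension at least $\dim IH^{2g-2}(A_g^{\mathrm{Sat}};\Q)-o(g-1)$.
\end{enumerate}
\end{theorem}

Thus the optimal slope is $2$ for every $n\geq3$. For $g=6$ the number in (ii) is $4-3=1$, by a computation of Ta\"ibi \cite[Appendix, Example 2]{HT}. So for odd $n$ one cannot replace $2g-2$ by $2g-1$ in Theorem~\ref{thm:main}. Ta\"ibi's computation uses Arthur's endoscopic classification, whose status is discussed in \cite{CPT}; none of our proofs use it. For even $n$ we do not determine the best additive constant. We make no claim about integral cohomology.

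\subsection{Earlier ranges}

Galatius and Randal-Williams proved that the homology of $X_g$ is stable in degrees up to $(g-3)/2$, with integer coefficients and for much more general manifolds \cite{GRW18}; see \cite{GRW17} for the general form of the stable calculation. For odd $n$, Sierra \cite{Sierra} obtained a rational range of slope $(3n-6)/(3n-5)$, and conjectured that the optimal slope is at least $1$. Krannich \cite{Krannich} proved a rational range of slope $1$ for block diffeomorphisms and homotopy automorphisms, and deduced the same for $X_g$ in degrees which are small compared to $n$. Theorem~\ref{thm:main} confirms Sierra's conjecture, for $n$ of either parity.

\subsection{Twisted coefficients and arithmetic groups}

We deduce Theorem~\ref{thm:main} from a stability theorem which allows coefficients in tensor powers of $H_g=H_n(W_g;\Q)$.

\begin{theorem}\label{thm:stab}
The map $H_d(X_g;H_g^{\otimes s})\to H_d(X_{g+1};H_{g+1}^{\otimes s})$ is an isomorphism if $d+s<N_g$, and is surjective if $d+s=N_g$.
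\end{theorem}

Let $G_g$ be the algebraic group of automorphisms of the intersection form on $H_g$, and let $\Gamma_g\subset G_g(\Z)$ be the image of $\pi_1X_g$. It is $\OO_{g,g}(\Z)$ if $n$ is even, $\Sp_{2g}(\Z)$ if $n=3,7$, and otherwise the theta subgroup of $\Sp_{2g}(\Z)$, which preserves $\sum x_iy_i$ modulo $2$ \cite{Kreck}.

Over $B\Gamma_g$, the flat bundle $H_g\otimes\R$ is the underlying real bundle of a complex bundle $E$ if $n$ is odd, and is a sum $H^+\oplus H^-$ of definite subbundles if $n$ is even. Let $\cR^*$ be the polynomial ring over $\Q$ on the symbols $\ch_{2j-1}(E)$, respectively $\ch_{2j}(H^+\otimes\C)$, for $j\geq1$. It maps to $H^*(\Gamma_g;\Q)$, compatibly with increasing $g$.

\begin{theorem}\label{thm:arith}
The map $\cR^i\to H^i(\Gamma_g;\Q)$ is an isomorphism for $i<N_g$ and is injective for $i=N_g$. If $V$ is a non-trivial irreducible algebraic representation of $G_g$, then $H^i(\Gamma_g;V)=0$ for $i<N_g$.
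\end{theorem}

In degrees up to about $g$ this is Borel's theorem \cite{Borel74,Borel81}, in the range made explicit by Tshishiku \cite{Tshishiku} and by Li and Sun \cite{LiSun}. Those results apply to all congruence subgroups. Our proof uses specific elements of $\Gamma_g$ which deeper congruence subgroups do not contain. The degree $2g-2$ also appears in Ta\"ibi's description of the intersection cohomology of $A_g^{\mathrm{Sat}}$ \cite[Appendix]{HT}.

\subsection{Outline of proof}

The overall plan, which combines a vanishing theorem for $\Gamma_g$ with classical invariant theory, is that of Krannich \cite{Krannich}. We have to bring both halves of it to slope $2$, and to carry it out for diffeomorphisms in all degrees.

In Section~\ref{sec:arith} we prove Theorem~\ref{thm:arith}. As in \cite{Grobner,LiSun}, we use Franke's filtration to reduce to square-integrable automorphic forms. By the Vogan--Zuckerman classification, only one family of non-trivial representations can contribute below degree $N_g$. Automorphic forms of this type have degenerate Fourier expansions, and an element of order two in $\Gamma_g$ forces the remaining coefficients to vanish.

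The coinvariants of $H_g^{\otimes w}$ are stable for $w\leq 2g+1$. We would therefore like the $d$th rational homotopy group of $X_g$ to be built from tensor powers $H_g^{\otimes w}$ with $w\leq d$. In Section~\ref{sec:homotopy} we obtain the bound $w\leq d+2$ from embedding calculus, following the analysis of Kupers and Randal-Williams \cite{KRWalg,KRWdisc}. This is not enough, because the error accumulates in products. We remove it for large genus using Goodwillie's disjunction theorem, and Lemma~\ref{lem:tame} transfers the improvement to all genera greater than $d$. The theorems are then proved in Section~\ref{sec:proofs}.

\section{Definitions and recollections}\label{sec:defs}

We keep $g$ fixed, and use $h\geq g$ for a variable genus.

\subsection{Weights}

We recall some classical invariant theory \cite{GW}. The traceless tensors in $H_h^{\otimes j}$ are those killed by all contractions. They form a representation $\bigoplus_{|\lambda|=j}V_\lambda(h)\otimes S^\lambda$ of $G_h\times\Sigma_j$, where the $S^\lambda$ are the irreducible representations of $\Sigma_j$. The non-zero $V_\lambda(h)$ are absolutely irreducible, self-dual and pairwise non-isomorphic, and every irreducible representation of $G_h$ is one of them. We call $|\lambda|$ the \emph{weight} of $V_\lambda(h)$.

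The quotient of $H_h^{\otimes j}$ by the traceless tensors has only constituents of weight less than $j$. Hence the restriction of $V_\lambda(h+1)$ to $G_h$ is the sum of $V_\lambda(h)$ and of representations of smaller weight.

Let $e_1,\dots,e_h$ be isotropic vectors, one in each hyperbolic summand of $H_h$. Tensors in their span are traceless. For each set of $|\lambda|$ distinct indices, $V_\lambda(h)$ therefore contains a non-zero tensor which is multilinear in the corresponding $e_i$. In particular
\begin{equation}\label{eq:dim}
\dim V_\lambda(h)\geq\binom h{|\lambda|}.
\end{equation}

Finally, the first and second fundamental theorems show that
\begin{equation}\label{eq:fft}
(H_h^{\otimes j})_{G_h}\lra(H_{h+1}^{\otimes j})_{G_{h+1}}\quad\text{is an isomorphism for }j\leq2h+1,
\end{equation}
because both sides then have a dual basis indexed by the perfect matchings of $j$ points.

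\subsection{Sequences of representations}

\begin{definition}
A \emph{sequence} $A$ consists of finite-dimensional algebraic representations $A_h$ of $G_h$, for $h\geq g$, and $G_h$-equivariant maps $A_h\to A_{h+1}$. Sequences form an abelian category with a tensor product. For a real number $w\geq 0$, let $\cT_w$ be the smallest full subcategory which contains the sequences $H^{\otimes j}$ for $j\leq w$ and is closed under kernels, cokernels and extensions.
\end{definition}

The category $\cT_w$ is closed under direct summands, and the constituents of its objects have weight at most $w$. Traceless tensors are the kernel of a map of sequences, so $V_\lambda\in\cT_{|\lambda|}$.

\begin{lemma}\label{lem:basic}
If $A\in\cT_v$ and $B\in\cT_w$, then $A\otimes B\in\cT_{v+w}$. If $A\in\cT_w$ and $w\leq2h+1$, then $(A_h)_{G_h}\to(A_{h+1})_{G_{h+1}}$ is an isomorphism.
\end{lemma}

\begin{proof}
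Both statements hold for tensor powers of $H$, the second by \eqref{eq:fft}. They are inherited by kernels, cokernels and extensions, because tensor products and coinvariants of algebraic representations are exact.
\end{proof}

The following lemma is an elementary substitute for the exactness properties of the specialisation functors of Sam and Snowden \cite{SamSnowden}.

\begin{lemma}\label{lem:tame}
Let $A\in\cT_{g+1}$ and $v\leq g$. If all constituents of $A_h$ have weight at most $v$ when $h$ is large, then $A\in\cT_v$.
\end{lemma}

\begin{proof}
Let $A_h^{\geq j}\subset A_h$ be the sum of the isotypic components of weight at least $j$. Restriction to $G_h$ does not increase weights, so these form a subsequence. By the description of restrictions above,
\[
A^{\geq j}/A^{\geq j+1}=\bigoplus_{|\lambda|=j}V_\lambda\otimes m_\lambda,\qquad m_\lambda(h)=\Hom_{G_h}(V_\lambda(h),A_h),
\]
for certain linear maps $m_\lambda(h)\to m_\lambda(h+1)$, defined whenever $V_\lambda(h)\neq0$. We claim that these maps are isomorphisms.

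If $|\lambda|\leq g$, we use the identification
\[
(A_h\otimes V_\lambda(h))_{G_h}=m_\lambda(h)\otimes(V_\lambda(h)\otimes V_\lambda(h))_{G_h},
\]
in which the last factor is one-dimensional. Both $A\otimes V_\lambda$ and $V_\lambda\otimes V_\lambda$ lie in $\cT_{2g+1}$, so the claim follows from Lemma~\ref{lem:basic}. If $|\lambda|\geq g+1$, we use that $m_\lambda$ is an exact functor of $A$ to reduce to $A=H^{\otimes j}$ with $j\leq g+1$. Then $m_\lambda$ is either zero or constant with value $S^\lambda$.

By the claim and the hypothesis, $V_\lambda\otimes m_\lambda$ is zero for $|\lambda|>v$, and is a sum of copies of $V_\lambda$ for $|\lambda|\leq v$. So $A$ is an iterated extension of objects of $\cT_v$.
\end{proof}

\subsection{Representations of the mapping class group}\label{sec:levi}

Let $\Lambda_h=\pi_1X_h$. Following \cite{KRWalg}, a finite-dimensional representation of $\Lambda_h$ is \emph{gr-algebraic} if it has a filtration whose quotients are pulled back from algebraic representations of $G_h$. This property is preserved by subquotients, extensions, tensor products, and restriction from $\Lambda_{h+1}$ to $\Lambda_h$.

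As $\Gamma_h$ is Zariski dense in $G_h$, the gr-algebraic representations are the representations of an extension of $G_h$ by a pro-unipotent group, the relative completion of $\Lambda_h$. This extension splits \cite{Hain}. Two lifts of a homomorphism from a reductive group are conjugate under the pro-unipotent kernel, so we may inductively choose splittings which are compatible with the maps $\Lambda_h\to\Lambda_{h+1}$.

Using these splittings, we regard every compatible system of gr-algebraic representations of the $\Lambda_h$ as a sequence. This operation is exact, preserves tensor products and composition factors, and has no effect on representations pulled back from $G_h$.

\section{Cohomology of the arithmetic groups}\label{sec:arith}

In this section we prove Theorem~\ref{thm:arith}, working with complex coefficients. Write $N=N_g$ and $H=H_g\otimes\R$. Let $G$ be $\Sp_{2g}(\R)$ or $\SO(g,g)$, and put $\Gamma=\Gamma_g\cap G$. Let $K$ be $\mathrm U(g)$ or $\mathrm S(\OO(H^+)\times\OO(H^-))$, with identity component $K^0$, and let $\fg=\mathfrak k\oplus\fp$ be the complexified Cartan decomposition. The group $\Gamma$ meets every component of $G$. Fix an irreducible algebraic representation $V$ of $G$.

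\subsection{Cohomological representations}

An element $x$ of $\sqrt{-1}\,\mathrm{Lie}(K)$ determines a parabolic subalgebra $\fq=\mathfrak l\oplus\fu$, where $\mathfrak l$ is the kernel of $\mathrm{ad}(x)$ and $\fu$ is the sum of its positive eigenspaces. Put $r(x)=\dim(\fu\cap\fp)$. We use the following results of Vogan and Zuckerman \cite[\S\S5--6]{VZ}.

\begin{enumerate}[(a)]
\item An irreducible unitary $(\fg,K^0)$-module with non-zero cohomology with coefficients in $V$ is one of the modules $A_\fq(\lambda)$. Here $\lambda$ is the highest weight of $V^\vee$, and it must be a character of $\mathfrak l$. The cohomology vanishes below degree $r(x)$. For $x=0$ the module is trivial.
\item The module $A_\fq(\lambda)$ contains the $K^0$-type of highest weight $\mu=\lambda+2\rho(\fu\cap\fp)$. The highest weight of any of its $K^0$-types is $\mu$ plus a sum of weights of $\fu\cap\fp$.
\item (Blattner's formula.) If a $K^0$-type $\tau$ occurs in $A_\fq(\lambda)$, then $H^*(\fu\cap\mathfrak k;\tau)$ and $\Sym(\fu\cap\fp)\otimes\C_\mu$ have a common $(\mathfrak l\cap\mathfrak k)$-constituent.
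\end{enumerate}

Call $x$ \emph{minimal} if it is conjugate to a multiple of $(1,0,\dots,0)$ in the symplectic case, or if it has rank $2$ as an endomorphism of $H_\C$ in the orthogonal case.

\begin{lemma}\label{lem:VZ}
If $x\neq0$, then $r(x)\geq g$, and this remains true with $g$ replaced by $g-1$. If in addition $x$ is not minimal, then $r(x)\geq N$.
\end{lemma}

\begin{proof}
In the symplectic case, $r(x)$ counts the pairs $i\leq j$ with $x_i+x_j\neq0$. If $x$ has one non-zero coordinate, then $r(x)=g$. If it has $a\geq2$ of them, then
\[
r(x)\geq a(g-a)+\tfrac12a(a+1)-\tfrac14a^2.
\]
The right side is concave in $a$. It equals $2g-2$ at $a=2$, and $g(g+2)/4>2g-3$ at $a=g$. So $r(x)\geq 2g-2$.

In the orthogonal case $\fp=H^+_\C\otimes H^-_\C$. Let $x$ have ranks $2a$ and $2b$ on the two factors. Its kernel on $\fp$ has dimension at most $(g-2a)(g-2b)+2ab$, so $r(x)\geq g(a+b)-3ab$. If $ab=0$, this is $g$ when $x$ is minimal and at least $2g$ otherwise. On the square $1\leq a,b\leq g/2$ the bound is smallest at a corner, where it takes the values $2g-3$, $g(g-1)/2$ and $g^2/4$. These are at least $g$ for $g\geq4$, and at least $2g-3$ for $g\geq6$.
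\end{proof}

\subsection{Reduction to square-integrable forms}

Let $\cA$ be the space of automorphic forms on $\Gamma\backslash G$ killed by a power of the annihilator of $V^\vee$ in the centre of the enveloping algebra. Let $\cA^2\subset\cA$ be the subspace of square-integrable forms. It is a direct sum of irreducible unitary modules. We use two theorems of Franke \cite[Theorems 18 and 14]{Franke}; see also \cite[\S3]{LiSun}. The first says that
\[
H^*(\Gamma;V)=H^*(\fg,K;\cA\otimes V).
\]
The second implies that $\cA/\cA^2$ is a summand of a module with a finite filtration, whose quotients are summands of direct sums of normalised induced modules
\begin{equation}\label{eq:ind}
\mathrm{Ind}_P^G\big(\pi\otimes\Sym(\fa^*)\otimes e^{\zeta}\big).
\end{equation}
Here $P=MAU$ is the Langlands decomposition of a proper standard parabolic subgroup, $\pi$ is an irreducible unitary representation of $M$, and the real part of $\zeta\in\fa^*_\C$ lies in the closed positive chamber.

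\begin{proposition}\label{prop:eis}
The map $H^i(\fg,K;\cA^2\otimes V)\to H^i(\Gamma;V)$ is an isomorphism for $i<N$ and is injective for $i=N$.
\end{proposition}

\begin{proof}
It suffices to show that if \eqref{eq:ind} has non-zero $(\fg,K^0)$-cohomology with coefficients in $V$ in degree $i$, then $i\geq N$. Write $\fn$ for the Lie algebra of $U$. By \cite[III.3.3]{BW} there is an $M$-dominant Weyl conjugate $\nu$ of the sum of $\rho$ and the highest weight of $V$, with the following two properties. First, $\nu|_\fa=-\zeta$. Secondly, $\pi$ has non-zero cohomology with coefficients in the representation of $M$ of highest weight $\nu-\rho$, in a degree $j\leq i-\ell$, where
\[
\ell=\#\{\text{roots }\beta\text{ of }\fn\mid\langle\nu,\beta\rangle<0\}.
\]

We begin with a standard estimate for $\ell$, cf.\ \cite{LiSchwermer}. Write $\nu=\nu_\fa+\nu_M$, and let $w_M$ be the longest element of the Weyl group of $M$. As $\pi$ is unitary and $M$ is split, the real infinitesimal character of $\pi$ is equal to its negative, so $w_M\nu_M=-\nu_M$. The involution $w_M$ permutes the roots $\beta$ of $\fn$, and
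\[
\langle\nu,\beta\rangle+\langle\nu,w_M\beta\rangle=2\langle\nu_\fa,\beta\rangle\leq0.
\]
Since $\nu$ is regular, every orbit of $w_M$ contributes to $\ell$. Hence
\begin{equation}\label{eq:length}
\ell\geq\tfrac12(\dim\fn+f),
\end{equation}
where $f$ is the number of roots of $\fn$ fixed by $w_M$.

Let $P_r$ denote a maximal parabolic subgroup stabilising an isotropic $r$-plane. For $P_r$ we have $\dim\fn=2r(g-r)+r(r\pm1)/2$, with the sign $+$ in the symplectic case. This is concave in $r$, and equals $2N-1$ at $r=2$. It follows by inspection that $\dim\fn\geq2N-1$ for all maximal parabolic subgroups except $P_1$ and those of type $P_g$. The same bound holds for the intersection of any two of these exceptions. So \eqref{eq:length} gives $\ell\geq N$ unless $P$ is $P_1$ or of type $P_g$.

For $P_g$ we have $f=\lceil g/2\rceil$ in the symplectic case and $f=\lfloor g/2\rfloor$ in the orthogonal case. Then \eqref{eq:length} gives $\ell\geq g(g+2)/4>2g-3$, respectively $\ell\geq\lfloor g^2/4\rfloor\geq2g-3$. In both cases $\ell\geq N$.

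For $P_1$, the group $M$ is the product of $\{\pm1\}$ and the group $G'$ of the same kind as $G$ and of genus $g-1$, and $\dim\fn\geq2g-2$. If $\pi$ is non-trivial on the identity component of $G'$, then $j\geq g-1$ by Lemma~\ref{lem:VZ}, and $\ell\geq g-1$ by \eqref{eq:length}. Thus $i\geq 2g-2$. Otherwise the coefficient representation is trivial on $G'$, so $\nu=(\nu_1,\rho_{G'})$. Now $\nu$ is regular and integral and $\nu_1\leq0$, so $-\nu_1$ is larger than every coordinate of $\rho_{G'}$. Therefore $\ell=\dim\fn\geq2g-2$.
\end{proof}

\subsection{The minimal representations do not occur}

\begin{proposition}\label{prop:L2}
If $\Pi\subset\cA^2$ is irreducible and does not consist of constant functions, then $H^i(\fg,K;\Pi\otimes V)=0$ for $i<N$.
\end{proposition}

Suppose that this group is non-zero. By Lemma~\ref{lem:VZ}, $\Pi$ contains $A_\fq(\lambda)$ for a minimal $x$, and $g\leq i<N$. In particular $g\geq3$. As $\lambda$ is a character of $\mathfrak l$, it has the form $(k,0,\dots,0)$. Put $m=g+k$.

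We will derive a contradiction from the Fourier expansions of the functions in $\Pi$. That such expansions are degenerate belongs to the theory of singular automorphic forms \cite{Freitag,Weissauer,Howe,Li}. We give direct proofs of what we need, based on the following observation. The annihilator of $\Pi$ in the enveloping algebra is stable under conjugation by $G(\C)$. So if it contains a conjugation-stable subspace which is preserved by the antipode, then this subspace also kills the functions in $\Pi$ when it acts by differentiation on the left.

\begin{proof}[Proof in the symplectic case]
After complex conjugation, we may assume that $x=(1,0,\dots,0)$. The weights of $\fu\cap\fp$ are then $\epsilon_1+\epsilon_j$ for $1\leq j\leq g$, and $\mu=(m+1,1,\dots,1)$. Let $\tau$ be this $K$-type. By (b), $\fp^-$ kills $\tau$, and hence $\Pi=\Sym(\fp^+)\tau$. Thus $\tau$ corresponds to a non-zero holomorphic Siegel modular form
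\[
F(Z)=\sum_Ta(T)e^{2\pi \sqrt{-1}\,\mathrm{tr}(TZ)}
\]
for $\Gamma$, with values in $\sigma=\Sym^m(\C^g)\otimes\det$.

Identify $\fp^+$ with the symmetric matrices, and consider the span of the $3\times3$ minors in $\Sym^3(\fp^+)$. Its weights $\delta$ satisfy $\sum\delta_j=6$ and $\delta_1\leq2$. The highest weight of any constituent of its tensor product with $\tau$ has the form $\mu+\delta$ for such a $\delta$. By (b), a $K$-type of $\Pi$ of highest weight $\mu+\delta$ with $\sum\delta_j=6$ has $\delta_1\geq3$. So the minors kill $\tau$. As $\fp^+$ is abelian, they kill all of $\Pi$.

The Lie algebra of the translations $Z\mapsto Z+B$ is conjugate to $\fp^+$ under $G(\C)$. By the observation above, the $3\times3$ minors of the matrix of partial derivatives kill $F$. Hence $a(T)=0$ unless $T$ has rank at most $2$, which is less than $g$.

The group $\Gamma$ contains the Levi subgroup $\GL_g(\Z)$, so $a(DTD^t)=\sigma(D)a(T)$ for $D\in\GL_g(\Z)$. It therefore suffices to consider those $T$ whose last row and column vanish. Such a $T$ is fixed by every $D$ which fixes $e_1,\dots,e_{g-1}$. Invariance under the maps $e_g\mapsto e_g+e_j$ shows that $a(T)$, as a polynomial in $e_1,\dots,e_g$, does not involve $e_g$. The reflection $e_g\mapsto-e_g$ then acts on $a(T)$ by its determinant $-1$. So every $a(T)$ vanishes, a contradiction.
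\end{proof}

\begin{proof}[Proof in the orthogonal case]
After changing the sign of the form, we may assume that $x$ is supported on $H^+$. Scale $x$ to have eigenvalue $1$ on an isotropic vector $e\in H^+_\C$, and let $H^+_0\subset H^+$ be its kernel, of dimension $g-2$. Then $\fu\cap\fp=e\otimes H^-_\C$ and $\mu=(m,0,\dots,0;0,\dots,0)$. Since $x$ is fixed by an element of $K\setminus K^0$, the restriction of $\Pi$ to $(\fg,K^0)$ is a multiple of $A_\fq(\lambda)$.

\smallskip
\noindent\emph{Step 1: a $K$-type.} A non-zero cohomology class is represented by a $K$-map $\eta\colon\Lambda^i\fp\otimes V^\vee\to\Pi$. The eigenvalues of $x$ on the source are at most $m$, so by (b) the image has $K^0$-type $\mu$. Choose a highest weight vector $v$ of this type with $\eta(v)\neq0$. It has eigenvalue $m$ and is invariant under $\SO(H_0^+)\times\SO(H^-)$, so it lies in
\[
\Lambda^g(e\otimes H^-)\otimes\big[\Lambda^{i-g}(H_0^+\otimes H^-)\big]^{\SO(H_0^+)\times\SO(H^-)}\otimes e^k.
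\]
As $i-g<g-2$, the middle factor is invariant under the full orthogonal groups. The product of a reflection of $H_0^+$ and a reflection of $H^-$ therefore acts on $v$ by $-1$. It follows that $\Pi$ contains the $K$-representation
\[
\tau=\mathcal H^m(H^+)\otimes\det(H^-),
\]
where $\mathcal H^m$ denotes the harmonic polynomials of degree $m$. As $\tau$ is self-dual, we obtain a non-zero function $\phi\colon\Gamma\backslash G\to\tau$ with components in $\Pi$, satisfying $\phi(y\kappa)=\kappa^{-1}\phi(y)$ for $\kappa\in K$.

\smallskip
\noindent\emph{Step 2: Pfaffians kill $\Pi$.} Write $X_{ab}=a\wedge b\in\Lambda^2H_\C=\fg$. Antisymmetrising $X_{ab}X_{cd}$ gives an equivariant map $\mathrm{Pf}$ from $\Lambda^4H_\C$ to the enveloping algebra, whose image is fixed by the antipode. The ideal $\mathfrak{so}(H^-)$ of $\mathfrak k$ lies in $\mathfrak l$, and acts trivially on $\fu\cap\mathfrak k$ and on $\C_\mu$. By (c), every $\mathfrak{so}(H^-)$-constituent of $\Pi$ occurs in the polynomial functions on $H^-$. There $X_{ab}$ acts as $a\partial_b-b\partial_a$, and $\mathrm{Pf}(\Lambda^4H^-)$ acts as zero by the Pl\"ucker relation. The representation $\Lambda^4H_\C$ of $\fg$ is irreducible, so the whole image of $\mathrm{Pf}$ kills $\Pi$.

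\smallskip
\noindent\emph{Step 3: invariance of Fourier coefficients.} Write the integral lattice as the sum of a hyperbolic plane and its complement $H'_\Z$, compatibly with the splitting $H=H^+\oplus H^-$. Let $a$ be a primitive isotropic vector in the plane. The group $U=\exp(a\wedge H')$ is the unipotent radical of the stabiliser of the line through $a$. It is abelian, and $\Gamma$ contains its lattice $\exp(a\wedge H'_\Z)$. Let $\phi=\sum_{\xi\in H'_\Z}\phi_\xi$ be the Fourier expansion along $U$.

Fix $\xi\neq0$. Differentiation on the left by $X_{ab}$, for $b\in H'$, multiplies $\phi_\xi$ by a fixed non-zero constant times $\langle\xi,b\rangle$. For $b,c,d\in H'$, the element $\mathrm{Pf}(a,b,c,d)$ is a non-zero multiple of
\[
X_{cd}X_{ab}+X_{db}X_{ac}+X_{bc}X_{ad}.
\]
Indeed, the commutators which arise from reordering involve the symmetric pairings of $b$, $c$ and $d$, and vanish on antisymmetrising. The Pfaffians kill $\phi_\xi$ on the right, and hence on the left. Taking $c,d\perp\xi$ and $\langle\xi,b\rangle\neq0$, we find that $X_{cd}$ kills $\phi_\xi$ on the left. So $\phi_\xi$ is left invariant under the identity component of the stabiliser of $\xi$ in $\SO(H')$.

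The group $\OO(H'_\Z)$ acts transitively on primitive vectors of a given norm \cite{Wall}, so $H'_\Z$ contains a hyperbolic plane orthogonal to $\xi$. The map which is $-1$ on this plane and $1$ on its complement lies in $\Gamma$ and fixes $\xi$. Hence $\phi_\xi$ is left invariant under it as well. This map is a product $s_{u_+}s_{u_-}$ of reflections in a positive and a negative vector of $\xi^\perp\subset H'$. The sets of positive and of negative vectors in $\xi^\perp$ are connected. Thus $\phi_\xi$ is left invariant under \emph{every} product $s_{u_+}s_{u_-}$ of this form.

\smallskip
\noindent\emph{Step 4: vanishing.} By the Iwasawa decomposition, $\phi_\xi$ is determined by its values at the points $y$ of the Levi subgroup $\GL_1(\R)\times\SO(H')$. For such a $y$, the spaces $E^\pm=y(H'\cap H^\pm)\cap\xi^\perp$ have dimension at least $g-2\geq 2$. Choose non-zero vectors $u_\pm\in E^\pm$. Conjugation by $y^{-1}$ carries both $\SO(E^+)$ and $s_{u_+}s_{u_-}$ into $K$. By Step 3, these conjugates fix $\phi_\xi(y)\in\tau$.

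A polynomial on $H^+$ which is invariant under $\SO(y^{-1}E^+)$ is also invariant under $\OO(y^{-1}E^+)$. The conjugate of $s_{u_+}s_{u_-}$ therefore acts on $\phi_\xi(y)$ through the factor $\det(H^-)$, that is, by $-1$. So $\phi_\xi=0$ for all $\xi\neq0$.

We conclude that $\phi$ is left invariant under $U$ as well as under $\Gamma$. The Lie algebra of its left stabiliser is non-zero and is normalised by the Zariski dense group $\Gamma$, so it is the whole of the simple Lie algebra of $G$. Hence $\phi$ is constant, which is impossible because $\tau$ is a non-trivial irreducible representation of $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arith}}

If $V$ is non-trivial, then $\cA^2$ contains no constants, and Propositions~\ref{prop:eis} and~\ref{prop:L2} give $H^i(\Gamma;V)=0$ for $i<N$. If $V$ is trivial, the constants are a summand of $\cA^2$. The map $H^i(\fg,K;\C)\to H^i(\Gamma;\C)$ is then an isomorphism for $i<N$ and is injective for $i=N$. Its source is the cohomology of the compact dual, which is the Lagrangian Grassmannian or the unoriented Grassmannian $\mathrm{Gr}_g(\R^{2g})$. In degrees at most $2g-2$, Chern--Weil theory identifies this with $\cR^*\otimes\C$.

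This proves the theorem for odd $n$. For even $n$, the cohomology of $\Gamma_g$ is the invariant part of the cohomology of its subgroup $\Gamma$ of index two. The only irreducible representations of $\OO_{g,g}$ with non-zero $\SO_{g,g}$-invariants are the trivial one and the determinant. The classes in $\cR^*$ are defined on $\Gamma_g$, and so are invariant. The result follows in these two cases as well.\qed

\section{Homotopy groups of the moduli spaces}\label{sec:homotopy}

The group $\Diff(W_h,D^{2n})$ acts by conjugation on all the spaces of maps considered in this section. This makes their homotopy groups into $\Lambda_h$-modules. When we say that a system of such modules lies in $\cT_w$, we mean that it is gr-algebraic and that the sequence defined in Section~\ref{sec:levi} lies in $\cT_w$.

\subsection{Self-embeddings}

Let $M_h$ be obtained from $W_h\setminus\mathrm{int}(D^{2n})$ by deleting a closed hemisphere of its boundary. For an open subset $U\subset M_h$, let $\Emb(U,M_h)$ be the space of embeddings which agree with the inclusion near $U\cap\partial M_h$. Put $E_h=\Emb(M_h,M_h)$. Cutting $M_{h+1}$ along a half-space leaves an open submanifold $M_h\sqcup M_1$. Extension by the inclusion of $M_1$, and restriction, give maps
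\begin{equation}\label{eq:zigzag}
E_h\lra\Emb(M_h\sqcup M_1,M_{h+1})\overset{\simeq}{\longleftarrow}E_{h+1}.
\end{equation}
These commute with conjugation by $\Diff(W_h,D^{2n})$. They are compatible with the stabilisation of diffeomorphisms, and with the Weiss fibre sequences
\begin{equation}\label{eq:weiss}
\Diff_\partial(D^{2n})\lra\Diff(W_h,D^{2n})\lra E_h
\end{equation}
of \cite{Kupers} and \cite[\S3]{KRWalg}.

\begin{proposition}\label{prop:emb}
For $i\geq1$ we have $\pi_i(E_h)\otimes\Q\in\cT_{i+3}$.
\end{proposition}

Kupers and Randal-Williams \cite{KRWalg} proved that these groups are gr-algebraic, using the tower and the spectral sequences below; see also \cite{KRWdisc}. We go through the calculation in order to keep track of weights and of stabilisation.

\begin{proof}
Let $T_k$ be the $k$th stage of the embedding calculus tower of $E_h$ \cite{Weiss}. It is the homotopy limit of the spaces $\Emb(U,M_h)$, where $U$ is the disjoint union of a collar and at most $k$ discs. Relative to its boundary, $M_h$ has only handles of index $n\leq2n-3$, so the connectivity of $E_h\to T_k$ tends to infinity with $k$ \cite{GoodwillieWeiss,GoodwillieKlein}. The tower has a model by topological monoids \cite{BdBW}. Hence $T_k$ and the fibre $L_k$ of $T_k\to T_{k-1}$ have abelian fundamental groups, and conjugation acts on their homotopy groups through $\Lambda_h$.

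The maps \eqref{eq:zigzag} extend equivariantly to the towers. The first is induced by the map of posets $U\mapsto U\cap M_h$. The second is restriction. It is an equivalence at each stage, because $M_h\sqcup M_1$ and $M_{h+1}$ have the same handles relative to their boundaries.

\smallskip
\noindent\emph{The first stage.} The space $T_1$ consists of the bundle maps $TM_h\to TM_h$ which are the identity over the boundary. The quotient $Z_h=M_h/\partial M_h$ is equivalent to a wedge of $n$-spheres, with $H^n(Z_h;\Q)=H_h$, and $M_h$ is parallelisable. So $\pi_i(T_1)\otimes\Q$ is an extension of $H_h\otimes\pi_{n+i}(M_h)$ by $H_h\otimes\pi_{n+i}(\SO(2n))$. The rational homotopy Lie algebra of $M_h$ is free on $H_h$. The group $\pi_{n+i}(M_h)\otimes\Q$ is spanned by the brackets of length $r$, where $(r-1)(n-1)=i$, and so $r+1\leq i/2+2$. Thus
\begin{equation}\label{eq:T1}
\pi_i(T_1)\otimes\Q\in\cT_{(i+4)/2}.
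\end{equation}

\smallskip
\noindent\emph{The higher layers.} Let $k\geq2$, and let $\Delta\subset M_h^k$ be the set where two points coincide or one lies on the boundary. By \cite[\S\S9--10]{Weiss}, $L_k$ is a space of sections, prescribed near $\Delta$, of a bundle over the unordered configuration space of $k$ points. The fibre $F_k$ is the total homotopy fibre of the $k$-cube of ordered configuration spaces of $M_h$. The first map of \eqref{eq:zigzag} extends a section by the base section over those configurations which meet $M_1$. The ordered configuration space is simply connected, so the Federer spectral sequence for $\pi_{q-p}(L_k)$ has rational second page
\begin{equation}\label{eq:federer}
\big[H^p(M_h^k,\Delta;\Q)\otimes\pi_q(F_k)\big]^{\Sigma_k}.
\end{equation}
We describe the two factors.

The space $M_h^k/\Delta$ is the quotient of $Z_h^{\wedge k}$ by its fat diagonal. Resolve the fat diagonal using the lattice of set partitions, whose intervals have homology only in the top degree. A partition with $j$ blocks then contributes a sum of copies of $H_h^{\otimes j}$ in degree
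\[
p=nj+(k-j).
\]
These degrees differ by multiples of $n-1\geq 2$, so there are no differentials. The description is natural in $Z_h$. Stabilisation is induced by the collapse $Z_{h+1}\to Z_h$, and hence is the standard map on tensor powers.

Forgetting the last point identifies $F_k$ with the total homotopy fibre of the cube $I\mapsto M_h\setminus I$, where $I$ ranges over the subsets of a set of $k-1$ points in a collar. The space $M_h\setminus I$ is a wedge of $n$-spheres and of one $(2n-1)$-sphere $t_\iota$ for each point $\iota\in I$. Therefore $\pi_*(F_k)\otimes\Q$ is the part of the free Lie algebra on $H_h$ and $t_1,\dots,t_{k-1}$ spanned by the words which involve every $t_\iota$. The group $\Lambda_h$ fixes the $t_\iota$. The words with $a\geq k-1$ letters $t_\iota$ and $b$ letters from $H_h$ form a summand of a sum of copies of $H_h^{\otimes b}$, naturally in $h$, and lie in degree
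\[
q=1+a(2n-2)+b(n-1).
\]

Put $m=2(a-k+1)+b+(k-j)\geq0$. The corresponding part of \eqref{eq:federer} lies in $\cT_{j+b}\subset\cT_{k+m}$, and has total degree
\[
i=q-p=(k-2)(n-2)-1+m(n-1)\geq k-3+2m.
\]
For fixed $k$ these degrees are congruent modulo $n-1$, so the Federer spectral sequence degenerates rationally. For $i\geq1$ we conclude that
\begin{equation}\label{eq:Lk}
\pi_i(L_k)\otimes\Q\in\cT_{(i+k+3)/2},\qquad\pi_i(L_k)\otimes\Q=0\ \text{ if }k>i+3.
\end{equation}

We also need the case $i=0$. Total degree zero occurs only for $n=k=3$, so in all other cases the set $\pi_0(L_k)$ is finite. If $n=k=3$, then $F_3$ is $8$-connected and $(M_h^3,\Delta)$ has homotopical dimension $9$. By obstruction theory, $\pi_0(L_3)$ is then a single cohomology group, given rationally by \eqref{eq:federer} with $p=q=9$. The connecting map $\pi_1(T_2)\to\pi_0(L_3)$ is the primary obstruction to lifting a loop, and so is a homomorphism. Hence \eqref{eq:Lk} also holds for $i=0$, if finite sets are treated as rationally zero.

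\smallskip
\noindent\emph{Induction up the tower.} For $i\geq1$ consider the exact sequence
\[
\pi_{i+1}(T_{k-1})\lra\pi_i(L_k)\lra\pi_i(T_k)\lra\pi_i(T_{k-1})\lra\pi_{i-1}(L_k).
\]
Starting from \eqref{eq:T1} and using \eqref{eq:Lk}, induction on $k$ shows that
\[
\pi_i(T_k)\otimes\Q\in\cT_{(i+k+3)/2}\quad\text{for all }i\geq1.
\]
By the vanishing statement in \eqref{eq:Lk}, we have $\pi_i(E_h)\otimes\Q=\pi_i(T_{i+3})\otimes\Q$, and this lies in $\cT_{i+3}$.
\end{proof}

The groups $\pi_*(\Diff_\partial(D^{2n}))$ are finitely generated \cite{Kupers}, and $\Lambda_h$ acts trivially on them. It follows from \eqref{eq:weiss} and Proposition~\ref{prop:emb} that $\pi_d(X_h)\otimes\Q$ is gr-algebraic for $d\geq2$, with constituents of weight at most $d+2$.

\subsection{Weights in large genus}

\begin{proposition}\label{prop:large}
Let $d\geq2$. If $h$ is sufficiently large, then every constituent of $\pi_d(X_h)\otimes\Q$ has weight at most $d$.
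\end{proposition}

\begin{proof}
Write $W=W_h\setminus\mathrm{int}(D^{2n})$, and let $\widetilde\Diff_\partial(W)$ be its block diffeomorphism group. There is an exact sequence of $\Lambda_h$-modules
\[
\pi_d\big(\widetilde\Diff_\partial(W)/\Diff_\partial(W)\big)\lra\pi_d(X_h)\lra\pi_d\big(B\widetilde\Diff_\partial(W)\big).
\]
We must exclude the finitely many $V_\lambda(h)$ with $d<|\lambda|\leq d+2$ from the image and the kernel of the second map.

\smallskip
\noindent\emph{The image.} By Berglund and Madsen \cite{BM}, the rationalisation of the right hand group is built from subquotients of two vector spaces. One is $H_h\otimes\pi_{n+d}(G/O)$. The other is the space of derivations of degree $d-1$ of the free graded Lie algebra on $H_h$, placed in degree $n-1$. Such derivations take generators to brackets of length $r\geq2$, where $d=(r-1)(n-1)+1\geq r+1$. The dimension of the image is therefore $O(h^d)$. By \eqref{eq:dim}, it has no constituent of weight greater than $d$ when $h$ is large.

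\smallskip
\noindent\emph{The kernel.} Regard $W$ as a boundary connected sum of $h$ manifolds of genus one. Let $\sigma_i$ be a diffeomorphism supported in the $i$th summand which acts by $-1$ on its middle homology. The $\sigma_i$ commute. Put $S=\{1,\dots,d+1\}$ and
\[
\Theta=\prod_{i\in S}(1-\sigma_i).
\]
If $d<|\lambda|\leq h$, then $V_\lambda(h)$ contains a non-zero tensor which is multilinear in $e_1,\dots,e_{|\lambda|}$, and $\Theta$ multiplies this tensor by $2^{d+1}$. It therefore suffices to show that $\Theta$ acts nilpotently on $\pi_d(\widetilde\Diff_\partial(W)/\Diff_\partial(W))\otimes\Q$.

By Hatcher's spectral sequence \cite[\S2]{Hatcher}, this group has a natural finite filtration whose quotients are subquotients of the groups $\pi_qC(W\times D^p)\otimes\Q$ with $p+q=d-1$. Here $C$ denotes the topological group of concordances, which is connected by Cerf's theorem \cite{Cerf}. The rational homotopy of a connected group injects into its rational homology. We are thus reduced to showing that $\Theta$ kills $H_q(C(W\times D^p);\Q)$ for $q\leq d$.

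For $T\subset S$, let $C_T\subset C(W\times D^p)$ be the subgroup of concordances which are the identity over the $i$th summand of $W$ for each $i\in S\setminus T$. Let $Q_i\subset W\times D^p$ be the product of $D^p$ with the cores of the two $n$-handles of the $i$th summand. Then $C_T$ is equivalent to the concordance group of the complement of tubular neighbourhoods of the $Q_i$ with $i\in S\setminus T$. The $Q_i$ are disjoint and have codimension $n\geq3$.

Goodwillie's multiple disjunction theorem (\cite[Theorem D]{Goodwillie90}, \cite[Theorem 2.9]{GKK}) implies the following. Let $Q$ and $Q'_1,\dots,Q'_r$, with $r\geq0$, be disjoint compact submanifolds of codimension at least $3$ in a manifold $M$, transverse to the boundary. Then the $r$-cube of spaces of concordance embeddings of $Q$ into the complements of unions of the $Q'_j$ is $1$-cartesian. There are natural fibre sequences
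\[
C(M\setminus\nu Q)\lra C(M)\lra CE(Q,M),
\]
where $\nu Q$ is a tubular neighbourhood and $CE$ is the space of concordance embeddings. By \cite[Propositions 1.6 and 1.18]{Goodwillie92}, every face of positive dimension of the cube $T\mapsto C_T$ is therefore $0$-cartesian. By the dual Blakers--Massey theorem \cite[Theorem 2.6]{Goodwillie92}, a $(d+1)$-cube with this property is $d$-cocartesian.

Since $C_T\cap C_{T'}=C_{T\cap T'}$, this says that the quotient of singular chain complexes
\[
S_*(C_S)\Big/\sum_{i\in S}S_*(C_{S\setminus i})
\]
has no homology in degrees at most $d$. Conjugation by $\sigma_i$ fixes $C_{S\setminus i}$ pointwise, as their supports are disjoint. So the chain map $\Theta\colon S_*(C_S)\to S_*(C_S)$ factors through this quotient. It is therefore zero on homology in degrees at most $d$.
\end{proof}

\subsection{The Torelli space}

Let $Y_h$ be the classifying space of the group of those diffeomorphisms in $\Diff(W_h,D^{2n})$ which act trivially on $H_h$, and put $I_h=\pi_1Y_h$. By Kreck \cite{Kreck}, $I_h$ is naturally an extension of $\Hom(H_n(W_h;\Z),\Phi)$ by a finite group, where $\Phi$ is a finitely generated abelian group depending only on $n$. Define sequences
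\[
\varpi_1=I_h^{\mathrm{ab}}\otimes\Q,\qquad\varpi_d=\pi_d(Y_h)\otimes\Q=\pi_d(X_h)\otimes\Q\quad(d\geq2).
\]
We assign degree $d$ to $\varpi_d$ and degree $1$ to $H$.

\begin{corollary}\label{cor:products}
Any tensor product of copies of $H$ and of the $\varpi_d$, of total degree at most $2g-2$, lies in $\cT_{2g}$.
\end{corollary}

\begin{proof}
Both $H$ and $\varpi_1$ lie in $\cT_1$. Let $2\leq d\leq2g-2$. By \eqref{eq:weiss}, $\varpi_d$ is an extension of the kernel of
\[
\pi_{d-1}(E_h)\otimes\Q\lra\pi_{d-2}(\Diff_\partial(D^{2n}))\otimes\Q
\]
by the cokernel of
\[
\pi_d(E_h)\otimes\Q\lra\pi_{d-1}(\Diff_\partial(D^{2n}))\otimes\Q.
\]
The targets are constant sequences of trivial representations. The kernel lies in $\cT_{d+2}$ by Proposition~\ref{prop:emb}. The second map factors through the coinvariants of its source. These are constant for $h\geq g$ by Lemma~\ref{lem:basic}, as $d+3\leq2g+1$. So the cokernel lies in $\cT_0$, and $\varpi_d\in\cT_{d+2}$.

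If $d\leq g-1$, then Lemma~\ref{lem:tame} and Proposition~\ref{prop:large} improve this to $\varpi_d\in\cT_d$. A product of total degree at most $2g-2$ has at most one factor of degree at least $g$, so it lies in $\cT_{2g}$ by Lemma~\ref{lem:basic}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Say that a map of graded vector spaces is an \emph{$N$-equivalence} if it is bijective in degrees less than $N$ and surjective in degree $N$. An $N$-equivalence of chain complexes induces an $N$-equivalence on homology. Consequently, if a map of first quadrant homology spectral sequences is an $N$-equivalence on some page, with respect to the total degree, then it is one on the abutments.

\subsection{Coinvariants of the homology of the Torelli space}

\begin{proposition}\label{prop:torelli}
For each $s\geq0$, the map
\[
\big(H_*(Y_g;\Q)\otimes H_g^{\otimes s}\big)_{G_g}\lra\big(H_*(Y_{g+1};\Q)\otimes H_{g+1}^{\otimes s}\big)_{G_{g+1}}
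\]
is a $(2g-2-s)$-equivalence.
\end{proposition}

\begin{proof}
Call a non-negatively graded sequence $A$ \emph{good} if it has the following property. For every tensor product $B$ of copies of $H$ and of the $\varpi_d$, of total degree $r$, the map $(A_g\otimes B_g)_{G_g}\to(A_{g+1}\otimes B_{g+1})_{G_{g+1}}$ is a $(2g-2-r)$-equivalence, with respect to the grading of $A$.

The sequence $\Q$ in degree zero is good, by Corollary~\ref{cor:products} and Lemma~\ref{lem:basic}. If $A$ is good, then so is $A\otimes\Sym(\varpi_d[d])$, because graded symmetric powers are summands of tensor powers. The functor $(-\otimes B_h)_{G_h}$ is exact. So goodness passes from a chain complex to its homology, and from a page of a spectral sequence to its abutment.

Let $\widetilde Y_h$ be the universal cover of $Y_h$. The Serre spectral sequence for the $d$th stage of its Postnikov tower begins with the tensor product of the homology of the previous stage and $\Sym(\varpi_d[d])$. By induction on $d$, we see that $H_*(\widetilde Y_h;\Q)$ is gr-algebraic and good.

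In particular $I_h$ acts unipotently on $H_q(\widetilde Y_h;\Q)$. As $I_h$ is an extension of a finitely generated abelian group by a finite group, the homology $H_*(I_h;H_q(\widetilde Y_h;\Q))$ is naturally computed by the Chevalley--Eilenberg complex
\[
\Sym(\varpi_1[1])\otimes H_q(\widetilde Y_h;\Q)
\]
of the abelian Lie algebra $\varpi_1$. So the second page of the spectral sequence of the covering $\widetilde Y_h\to Y_h$ is good. Hence $H_*(Y_h;\Q)$ is good, and we take $B=H^{\otimes s}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:stab} and \ref{thm:main}}

The fibre sequences $Y_h\to X_h\to B\Gamma_h$ give spectral sequences
\begin{equation}\label{eq:serre}
E^2_{p,q}(h)=H_p\big(\Gamma_h;H_q(Y_h;\Q)\otimes H_h^{\otimes s}\big)\Longrightarrow H_{p+q}(X_h;H_h^{\otimes s}).
\end{equation}
The coefficients are algebraic representations of $\Gamma_h$ by \cite[Theorem A]{KRWalg}. For $h\geq g$ and $p<N_g$, Theorem~\ref{thm:arith} therefore gives natural isomorphisms
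\[
E^2_{p,q}(h)\cong(\cR^p)^\vee\otimes\big(H_q(Y_h;\Q)\otimes H_h^{\otimes s}\big)_{G_h}.
\]
By Proposition~\ref{prop:torelli}, the map $E^2_{p,q}(g)\to E^2_{p,q}(g+1)$ is bijective if $p+q+s<N_g$. It is surjective if $p+q+s=N_g$ and $p<N_g$.

The remaining case is $p=N_g$ and $q=s=0$. Here $H^{N_g}(\Gamma_{g+1};\Q)=\cR^{N_g}$ injects into $H^{N_g}(\Gamma_g;\Q)$ by Theorem~\ref{thm:arith}, so the map is again surjective. It is thus an $(N_g-s)$-equivalence on second pages, and Theorem~\ref{thm:stab} follows.

Now take $s=0$. As $N_h$ increases with $h$, the map
\[
\varprojlim_hH^d(X_h;\Q)\lra H^d(X_g;\Q)
\]
is bijective for $d<N_g$ and injective for $d=N_g$. By \cite[Theorem 1.1]{GRW14} this map is $\alpha_g$, which proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem \ref{thm:sharp}}

We first check that $\cR^*\to\varprojlim H^*(X_h;\Q)$ is injective. The ring $\cR^*$ has one generator in each positive degree $4i-2n$. By the family signature theorem \cite{Atiyah,RWsig}, this generator maps to a non-zero multiple of $\kappa_{\mathcal L_i}$, where $\mathcal L_i$ is the Hirzebruch polynomial. In $\mathcal L_i$ we may set $p_n=e^2$, and $p_j=0$ for $j>n$ or $j<(n+1)/4$.

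Every monomial of degree $4i$ in the Pontryagin classes has a non-zero coefficient in $\mathcal L_i$ \cite{BB}. Every integer $i>n/2$ is a sum of integers between $(n+1)/4$ and $n$. So $\kappa_{\mathcal L_i}$ is a non-zero linear combination of the generators $\kappa_c$ with $c\in\mathcal B$. These combinations lie in distinct degrees, and are therefore algebraically independent.

To prove (i), it is now enough to find a non-zero element of $\cR^*$, of the stated degree, which vanishes on $\Gamma_g$. For even $n$ take the Pontryagin class $p_{\lfloor g/2\rfloor+1}(H^+)$, which vanishes because $H^+$ has rank $g$. For odd $n$, the classes $\ch_{2j}(E)$ with $j\geq 1$ vanish because $E\oplus\overline E$ is flat. So $c_g(E)$ is the image of the non-zero element $\ch_1^g/g!+\cdots$ of $\cR^{2g}$. It is the Euler class of a flat bundle with structure group in $\mathrm{SL}_{2g}(\Z)$, and is rationally zero by Sullivan's theorem \cite{Sullivan}.

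For (ii), let $n$ be odd and $N=2g-2$, so that $\dim\cR^N=o(g-1)$. For the group $\Sp_{2g}(\Z)$ and trivial coefficients, $H^N(\fg,K;\cA^2)$ is the $L^2$-cohomology of the associated locally symmetric space \cite{BC}. By the Zucker conjecture \cite{Looijenga,SaperStern}, it is $IH^N(A_g^{\mathrm{Sat}};\C)$. It injects into $H^N(\Sp_{2g}(\Z);\C)$ by Proposition~\ref{prop:eis}, and this injects into $H^N(\Gamma_g;\C)$ by transfer. Hence
\[
u=\dim H^N(\Gamma_g;\Q)-\dim\cR^N
\]
is at least the number in the statement.

Take $h$ large, and consider the map $E_r(h)\to E_r(g)$ of the cohomology spectral sequences dual to \eqref{eq:serre}, with $s=0$. We have shown that on the second page, and hence on every page, it is bijective in total degrees less than $N$ and injective in total degree $N$. It therefore identifies the images of all differentials which end in position $(N,0)$. No differentials leave this position, so the cokernel there has dimension $u$ on every page. Thus $\dim H^N(X_g;\Q)\geq\dim H^N(X_h;\Q)+u$, as required.\qed

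\end{document}
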